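\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage[british]{babel}
\usepackage{geometry}

\title{Gallai's path decomposition conjecture for triangle-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\sm}{\setminus}
\newcommand{\In}{\subseteq}

\begin{document}

\begin{abstract}\noindent
Gallai conjectured in the 1960s that every connected graph on $n$ vertices can be decomposed into at most $\lceil n/2\rceil$ paths. We prove the following for every graph $G$ on $n$ vertices.
\begin{itemize}
\item[(i)] If $G$ is triangle-free, then $G$ can be decomposed into at most $\lfloor n/2\rfloor$ paths.
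\item[(ii)] The same holds if the vertices of even degree span no triangle.
\item[(iii)] In general $(n+\nu)/2$ paths suffice, where $\nu$ is the maximum number of vertex-disjoint triangles spanned by the vertices of even degree.
\end{itemize}
All three bounds are attained. In particular, Gallai's conjecture holds for all bipartite graphs. The proof extends Lov\'asz's rotation method so that it can pass through vertices at which no path ends.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Glock, K\"uhn and Osthus \cite{GKO} studied four classical decomposition conjectures in the setting of dense quasirandom graphs. Three of these have now been settled, either in full or for large parameters: the Erd\H{o}s--Gallai conjecture \cite{OAI}, the linear arboricity conjecture for large maximum degree \cite{LAC}, and the overfull subgraph conjecture for large order \cite{CFS}. This paper concerns the fourth.

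\subsection{Decompositions of triangle-free graphs}

Lov\'asz \cite{L} proved that the edges of every graph on $n$ vertices can be partitioned into at most $\lfloor n/2\rfloor$ paths and cycles. He was motivated by the following conjecture, according to which the cycles are essentially not needed.

\begin{conj}[Gallai, see \cite{L}]\label{conj:gallai}
Every connected graph on $n$ vertices can be decomposed into at most $\lceil n/2\rceil$ paths.
\end{conj}

Dean and Kouider \cite{DK} and Yan \cite{Y} showed that $\lfloor 2n/3\rfloor$ paths always suffice. The conjecture is known for graphs of maximum degree at most five \cite{BP}, for planar graphs \cite{BBB} and, more generally, for $K_5$-minor-free graphs \cite{ZLH}. It holds for dense quasirandom graphs \cite{GKO}, and it holds asymptotically for graphs of linear minimum degree \cite{GGKO}.

The triangle-free case has received particular attention. Harding and McGuinness \cite{HM} proved a bound in terms of the girth, which gives $5n/8$ paths for triangle-free graphs. Chu, Fan and Zhou \cite{CFZ} improved this to $3n/5$. Very recently it was shown in \cite{Trees} that a triangle-free graph with a perfect matching can be decomposed into $n/2$ trees of sublinear maximum degree. We settle the triangle-free case, with no assumption on the order, the degrees or the connectivity.

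\begin{theorem}\label{thm:trianglefree}
Every triangle-free graph on $n$ vertices can be decomposed into at most $\lfloor n/2\rfloor$ paths.
\end{theorem}

The bound is attained whenever all degrees are odd, since then some path has to end at each vertex.

\subsection{Triangles on the vertices of even degree}

The \emph{E-subgraph} of a graph $G$ is the subgraph induced by the vertices of even degree. Lov\'asz's theorem implies that $\lfloor n/2\rfloor$ paths suffice if the E-subgraph has at most one vertex. Pyber \cite{P} extended this to the case when the E-subgraph is a forest, and Fan \cite{F} to the case when each of its blocks is triangle-free and has maximum degree at most three. Botler and Sambinelli \cite{BS} proved Conjecture~\ref{conj:gallai} when the E-subgraph has maximum degree at most three. Our main result needs no bound on the degrees.

\begin{theorem}\label{thm:main}
Let $G$ be a graph on $n$ vertices and let $W$ be an independent set in its E-subgraph. Suppose that deleting $W$ and all neighbours of $W$ makes the E-subgraph triangle-free. Then $G$ can be decomposed into at most $(n+|W|)/2$ paths.
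\end{theorem}

Equality holds for disjoint unions of complete graphs of odd orders at least three, with one vertex of $W$ in each component. Theorem~\ref{thm:trianglefree} follows by taking $W=\emptyset$.

\begin{cor}\label{cor:nu}
Let $G$ be a graph on $n$ vertices and let $\nu$ be the maximum number of vertex-disjoint triangles in its E-subgraph. Then $G$ can be decomposed into at most $(n+\nu)/2$ paths. In particular, Conjecture~\ref{conj:gallai} holds if $\nu\le 1$.
\end{cor}

Indeed, as long as the E-subgraph contains a triangle, put a vertex of this triangle into $W$ and delete this vertex and its neighbours. The triangles used are vertex-disjoint, so $|W|\le\nu$. Since $\nu\le n/3$, Corollary~\ref{cor:nu} also contains the bound of \cite{DK,Y}. Conjecture~\ref{conj:gallai} remains open in general: our argument loses half a path for each vertex of $W$, and we do not know how to use connectivity to recover this loss.

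Our starting point is the method of Lov\'asz \cite{L}. One deletes stars in order to make degrees odd, decomposes the remaining graph, and restores the stars by rotating paths. This does not increase the size of the decomposition, but some paths close up into cycles through the centres of the stars. We show that any number of cycles can be opened at no cost by a single path which meets them all, provided that nearly all vertices of this path are ends of paths.

The main difficulty is to provide such a path for every star without exceeding $n/2$. We reserve short paths through the centres. For the count to work, the rest of the graph has to be decomposed so that no path ends at an end of a reserved path. Such vertices obstruct Lov\'asz's rotations. However, we show that rotations can pass through them if the edges around them form a tree. We arrange this by deleting cycles, following the order in which the stars were chosen. The same order ensures that, when everything is restored, each reserved path picks up only vertices which do not prevent it from doing its job.

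Section~\ref{sec:notation} contains our notation, and in Section~\ref{sec:tools} we prove four lemmas on rotations. In Section~\ref{sec:stars} we choose the stars and the reserved paths. In Section~\ref{sec:inner} we decompose the graph without its stars, and in Section~\ref{sec:paths} we restore the stars and prove Theorem~\ref{thm:main}. The proof is self-contained.

\section{Notation}\label{sec:notation}

All graphs are finite and simple. We write $|G|$ for the order of $G$ and $N_G(v)$ for the neighbourhood of $v$. We write $G-U$ for the graph obtained by deleting a vertex set $U$, and $G\sm H$ for the graph obtained by deleting the edges of a subgraph $H$. A vertex is \emph{odd} or \emph{even} in $G$ according to the parity of its degree. A \emph{$U$-path} is a path whose interior vertices all lie in $U$. In particular, every edge is a $U$-path.

A \emph{decomposition} of $G$ is a family $\cD$ of paths and cycles, its \emph{members}, which together contain every edge of $G$ exactly once. It is a \emph{path decomposition} if all members are paths. We allow a path to consist of a single vertex, in which case it has two ends at this vertex. Let $\cD(v)$ be the number of ends of paths at $v$. We call $v$ \emph{bare} if $\cD(v)=0$. Since $\cD(v)$ has the same parity as the degree of $v$, an odd vertex is never bare.

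We say that $\cD$ is \emph{transformed} into $\cD'$ if $\cD'$ is obtained by modifying the members of $\cD$, without creating or discarding any. Thus $|\cD'|=|\cD|$, and we can speak of the vertices which a member \emph{gains} or \emph{loses}. A member keeps its name when it is modified.

\section{Tools and preliminary results}\label{sec:tools}

\subsection{Rotations in a tree}

Let $r\in V(G)$ and $U\In V(G)\sm\{r\}$. Let $U'$ be the vertex set of the component of $G[U\cup\{r\}]$ which contains $r$. We write $T_G(r,U)$ for the subgraph formed by all edges of $G$ with an endvertex in $U'$. We call $r$ its \emph{root}, and its vertices outside $U'$ its \emph{terminals}. So the terminals are the vertices outside $U\cup\{r\}$ which are joined to $r$ by a $U$-path.

Suppose that $T_G(r,U)$ is a tree. Then every terminal $u$ is a leaf of this tree. The path $\rho(u)$ from $u$ to $r$ in the tree is the \emph{route} of $u$. For a set $S$ of terminals, let $\rho(S)$ be the union of their routes. If $U=\emptyset$, then the tree is a star, and the following lemma is the construction of Lov\'asz \cite{L}.

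\begin{lemma}\label{lem:rotate}
Suppose that $T_G(r,U)$ is a tree. Let $S$ be a set of terminals with edge-disjoint routes and let $\cD$ be a decomposition of $G\sm\rho(S)$. Suppose that at some of the terminals, one end of a path of $\cD$ has been marked. Then there is a set $S'$ of at most $|S|$ terminals without a mark, with edge-disjoint routes, such that $\cD$ can be transformed into a decomposition $\cD'$ of $G\sm\rho(S')$ with the following properties.
\begin{itemize}
\item[(i)] $\cD'(v)=\cD(v)-\mathbf 1_S(v)+\mathbf 1_{S'}(v)$ for all $v\ne r$, and $\cD'(r)\ge\cD(r)$.
\item[(ii)] Members gain only vertices of $U\cup\{r\}$ and lose only vertices of $U$. The cycles of $\cD$ are unchanged.
\item[(iii)] A path which does not gain $r$ remains a path. If some path gains $r$ and remains a path, then $\cD'(r)>\cD(r)$.
\item[(iv)] If $|S|=1$, then all paths remain paths. If in addition $S'=\emptyset$, then $\cD'(r)=\cD(r)+1$.
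\end{itemize}
\end{lemma}

\begin{proof}
Let $T:=T_G(r,U)$. For each vertex of $S$ in turn, we run the following process with this vertex as the first \emph{current} terminal. The route of the current terminal $u$ will always be uncovered.

If $u$ has no mark, put $u$ into $S'$ and stop. Otherwise let $P$ be the path with the marked end at $u$. If $\rho(u)$ meets $P$ only in $u$, then \emph{extend} $P$ by $\rho(u)$ and stop. If not, let $t$ be the first vertex of $\rho(u)$ after $u$ which lies on $P$. If $t=r$ and $P$ has previously been extended to $r$ at its other end, then \emph{close} $P$ into the cycle $P\cup\rho(u)$ and stop.

In the remaining case we \emph{rotate} $P$. Traverse $P$ from $u$, let $u'$ be the last terminal before $t$, and let $\sigma$ be the subpath of $P$ from $u'$ to $t$. All edges of $G$ at non-terminal vertices of $T$ belong to $T$, so $\sigma\In T$. If $t\neq r$, then the edge of $T$ leading from $t$ towards $r$ is uncovered. Hence $\sigma$ is an initial segment of $\rho(u')$. Also $u'\ne u$, as the edge of $T$ at $u$ is uncovered. Remove the edges and interior vertices of $\sigma$ from $P$, and add the segment of $\rho(u)$ from $u$ to $t$. This gives a path in which the end at $u$ has moved to $u'$, and the moved end is left unmarked. Now $\rho(u')$ is uncovered instead of $\rho(u)$, and $u'$ becomes the current terminal.

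We claim that no terminal becomes current twice. A rotation cannot lead to a vertex of $S$ which is still waiting for its turn, or to a vertex of $S'$, since their routes are uncovered. So consider the first repetition, which arises from a rotation as above. When $u'$ was current before, its edge $e$ in $T$ was added to the path with the marked end at $u'$, and $e$ has stayed on this path. So this path is $P$, its two original ends were the marked ends at $u'$ and $u$, and it has been modified exactly once.

Suppose that this modification was a rotation. Then, starting from $u$, the path $P$ traverses $e$ towards $u'$. This is impossible, as $\sigma$ traverses $e$ away from $u'$. Suppose instead that it was an extension. Then $P$ contains $\rho(u')$, and $t\ne r$ since we did not close $P$. The edge of $T$ from $t$ towards $r$ now lies both on $\rho(u')\In P$ and on the uncovered route $\rho(u)$, which is again impossible.

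This proves the claim. So each marked end is available when it is needed, and the process terminates. Properties (i)--(iv) follow from the description of the three operations. For (i) and (iii), note that closing a path only removes an end at $r$ which was created by an earlier extension.
\end{proof}

Unless stated otherwise, we apply Lemma~\ref{lem:rotate} with an end marked at every terminal which is not bare. Thus $S'=\emptyset$ if no terminal is bare.

\subsection{Restoring routes and cycles}

The next two lemmas give conditions under which edges can be restored without creating cycles. The first follows an idea of Pyber \cite{P} and Fan \cite{F}: an edge which cannot be added in one direction may be added in the other.

\begin{lemma}\label{lem:routes}
Suppose that $T_G(r,U)$ is a tree and that $S$ is a set of terminals with edge-disjoint routes. Suppose that all terminals are odd in $G\sm\rho(S)$. If $|S|\ge2$, suppose also that for every $v\in S$, the graph $T_G(v,U)$ is a tree whose terminals other than $r$ are odd in $G$. Then every path decomposition of $G\sm\rho(S)$ can be transformed into a path decomposition of $G$ such that the following hold.
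\begin{itemize}
\item[(i)] The number of ends changes only at vertices of $S\cup\{r\}$.
\item[(ii)] Members lose only vertices of $U$. They gain only vertices of $U\cup\{r\}$ and vertices of $S$ which are not bare in the new decomposition.
\end{itemize}
\end{lemma}

\begin{proof}
No terminal is bare, so Lemma~\ref{lem:rotate} gives a decomposition of $G$ in which every cycle contains $r$. If $|S|\le1$, then there are no cycles. Otherwise we open the cycles one at a time. Note that a bare terminal is even in $G$ and therefore lies in $S$.

Let $C$ be one of the cycles. Following $C$ from $r$ until it first reaches a terminal $w$, we see that $\rho(w)\In C$. Mark an end at every terminal which is not bare. Then remove the edges and interior vertices of $\rho(w)$ from $C$. This leaves a path from $w$ to $r$. Apply Lemma~\ref{lem:rotate} to $\{w\}$ with these marks. If all edges are now covered, then we have opened $C$, and the only change in the numbers of ends is an increase by two at $r$.

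Otherwise the uncovered edges form the route of a terminal $v$ which was bare, so $v\in S$. Read backwards, this is the route of $r$ in $T_G(v,U)$. The vertex $r$ has an end because we opened $C$ there, and the other terminals of $T_G(v,U)$ are odd. So Lemma~\ref{lem:rotate} with root $v$ covers this route. Again we have opened $C$, and the only change in the numbers of ends is an increase by two at $v$. By Lemma~\ref{lem:rotate}(iv), no new cycle appears in either case. Repeating this gives the required path decomposition.
\end{proof}

\begin{lemma}\label{lem:cycle}
Let $U\In V(G)$ and let $C$ be a cycle of $G$ with at least two vertices outside $U$. Suppose that every $r\in V(C)\sm U$ is odd in $G$, and that $T_G(r,U)$ is a tree whose terminals are odd in $G$. Then every path decomposition of $G\sm C$ can be transformed into a path decomposition of $G$ with the same number of ends at each vertex. Members lose only vertices of $U$ and gain only vertices of $U\cup V(C)$.
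\end{lemma}

\begin{proof}
Let $r_0,\dots,r_{k-1}$ be the vertices of $C$ outside $U$ in cyclic order, and let $r_k:=r_0$. For $i=0,\dots,k-1$ in turn, restore the segment of $C$ between $r_{i+1}$ and $r_i$ by applying Lemma~\ref{lem:rotate} with root $r_i$ and $S=\{r_{i+1}\}$. This moves one end from $r_{i+1}$ to $r_i$. The tree used is a subtree of $T_G(r_i,U)$, so its terminals had ends initially. At this moment only the root $r_i$ can have fewer ends than it had initially. Hence no terminal is bare, and the segment is indeed restored.
\end{proof}

\subsection{Turning cycles into paths}

The next lemma implies, for example, that any $t$ edge-disjoint cycles through a common vertex can be decomposed into $t+1$ paths. For $t\le6$ this was proved by Chu and Wang \cite[Lemma~2.3]{CW}.

\begin{lemma}\label{lem:open}
Let $\cD$ be a decomposition of $G$, let $P\in\cD$ be a path, and let $\cC\In\cD$ be a set of cycles which all meet $P$. Suppose that at most one bare vertex of $P$ has a bare neighbour in $G$. Then $\cD$ can be transformed into a decomposition $\cD'$ of $G$ such that the following hold.
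\begin{itemize}
\item[(i)] The members of $\cC$ become paths, all paths remain paths, and all other cycles are unchanged.
\item[(ii)] $\cD'(v)\ge\cD(v)$ for all $v$.
\item[(iii)] A member outside $\cC\cup\{P\}$ loses no vertex, and it gains a vertex $v$ only if $\cD'(v)\ge2$.
\end{itemize}
\end{lemma}

\begin{proof}
We open one cycle of $\cC$ while preserving the hypotheses, and then use induction. Orient $P$, and let $v$ be its last vertex which lies on some cycle $C\in\cC$. Let $P^-$ and $P^+$ be the parts of $P$ up to $v$ and from $v$ onwards. So every cycle of $\cC$ meets $P^-$, and $P^+$ meets $C$ only in $v$.

For each neighbour $u$ of $v$ which is not bare, fix an end at $u$ and let $P_u$ be its path. If $v\in V(P_u)$, let $f(u)$ be the vertex preceding $v$ when $P_u$ is traversed from $u$. The edge $f(u)v$ determines both the path and the side of $v$ on which $u$ lies, so $f$ is injective. The two neighbours of $v$ on $C$ are not values of $f$. Hence iterating $f$ from these two vertices gives two disjoint finite sequences. Choose one of them, say $u_1,\dots,u_m$, which does not finish at a bare vertex of $P$ with a bare neighbour.

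Delete $vu_1$ from $C$. For each $k<m$, replace the edge $u_{k+1}v$ of $P_{u_k}$ by $u_kv$. Each replacement reverses the part of a path on one side of $v$. In particular, $P$ still consists of two paths $P^-$ and $P^+$ starting at $v$, with the same vertex sets as before. Now only $vu_m$ is uncovered, each of $v$ and $u_m$ has one more end than in $\cD$, and all other vertices have as many ends as in $\cD$. Since $f(u_m)$ is undefined, one of the following holds, where `bare' refers to $\cD$.
\begin{itemize}
\item[(a)] $u_m$ is not bare and $v\notin V(P_{u_m})$. Extend $P_{u_m}$ by $u_mv$.
\item[(b)] $u_m$ is bare and has no bare neighbour. Restore $vu_m$ by Lemma~\ref{lem:rotate}, with root $u_m$, $U=\emptyset$ and $S=\{v\}$.
\item[(c)] $u_m$ is bare and does not lie on $P$. Attach $P^+$ to the path obtained from $C$, and replace $P$ by $P^-$ together with $vu_m$.
\end{itemize}
Compared with $\cD$, the number of ends has increased by two at $v$ in case (a), and at $u_m$ in cases (b) and (c). It is unchanged elsewhere. A member other than $C$ can only have gained the vertex with the two new ends. The remaining cycles of $\cC$ still meet $P$. So the hypotheses are preserved, and (i)--(iii) follow by induction.
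\end{proof}

\section{Stars and reserved paths}\label{sec:stars}

From now on, let $G$ and $W$ be as in Theorem~\ref{thm:main}. Let $I_0$ be the set of isolated vertices of the E-subgraph, and let $V_0$ consist of $I_0$ and the odd vertices of $G$. We construct sets $V_0\In V_1\In\dots\In V_s$ in steps, until all vertices have been included.

Suppose that $F_j:=G-V_{j-1}$ is non-empty. All its vertices are even in $G$, and the construction ensures that none of them is isolated in $F_j$. In step $j$ we choose a list of at most three vertices of $F_j$, called \emph{centres}, and a \emph{reserved path} $R_j$ through them. We use the first of the following cases which applies, and abbreviate $N_{F_j}$ by $N$.

\medskip\noindent\textbf{Case 1:} $F_j$ contains a vertex $x\in W$.

The only centre is $x$. Add a new vertex $x^*$ adjacent only to $x$, and let $R_j:=x^*x$.

\medskip
Once Case~1 no longer applies, $F_j$ will contain no neighbour of $W$ and so will be triangle-free.

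\medskip\noindent\textbf{Case 2:} Some vertex $x$ is even in $F_j$.

Choose $x'\in N(x)$. The centres are $x,x'$, and $R_j:=xx'$.

\medskip
In the remaining cases every vertex of $F_j$ is odd in $F_j$, and hence has a neighbour in $V_{j-1}$.

\medskip\noindent\textbf{Case 3:} Some edge $xz$ of $F_j$ lies in a triangle $xyz$ of $G$.

Then $y\in V_{j-1}$. The centres are $x,z$, and $R_j:=xyz$.

\medskip
In Cases 4--6 no edge of $F_j$ lies in a triangle of $G$. Fix a vertex $x$ of $F_j$ and a neighbour $y\in V_{j-1}$ of $x$. If possible, also fix a neighbour $z\in V(F_j)$ of $y$ with $N(z)\not\In N(x)$. Note that $z\notin N(x)\cup\{x\}$.

\medskip\noindent\textbf{Case 4:} $z$ exists and $|N(z)\sm N(x)|$ is odd.

The centres are $x,z$, and $R_j:=xyz$.

\medskip\noindent\textbf{Case 5:} $z$ exists and $|N(z)\sm N(x)|$ is even.

Choose $z'\in N(z)\sm N(x)$. The centres are $x,z,z'$, and $R_j:=xyzz'$.

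\medskip\noindent\textbf{Case 6:} $z$ does not exist.

The only centre is $x$, and $R_j:=xy$. (This path may be extended by one edge in Section~\ref{sec:inner}.)

\medskip
Let $X_j$ be the set of centres, and let $L_j$ be the set of all other vertices of $F_j$ which are adjacent to a centre. Each vertex of $L_j$ becomes a \emph{leaf} of the first centre in the list to which it is adjacent. In Case~3 we also make $z$ a leaf of $x$. The \emph{star} of a centre consists of the edges to its leaves, and may be empty. Let $I_j$ be the set of isolated vertices of $F_j-(X_j\cup L_j)$. Obtain $V_j$ from $V_{j-1}$ by adding $X_j\cup L_j\cup I_j$, and also $x^*$ in Case~1.

The steps in Case~1 come first and $W$ is independent. So every vertex of $W$ ends up in some $X_j$ or $I_j$, and then has no neighbour outside $V_j$. This justifies the remark after Case~1.

Let $p_j$ and $q_j$ be the first and last vertex of $R_j$. In Cases 3--6 let $y_j:=y$. In Cases 2 and~5 let $c_j$ be the neighbour of $q_j$ on $R_j$. Let $G^+$ be $G$ together with the new vertices and their edges, so $|G^+|\le n+|W|$. Finally, let $H$ be obtained from $G^+$ by deleting all the stars. The reserved paths are edge-disjoint paths in $H$. Put $X:=\bigcup_jX_j$ and $I:=\bigcup_j I_j$, where $X_0:=\emptyset$.

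\begin{prop}\label{prop:H}
The following hold for all $j$.
\begin{itemize}
\item[(H1)] Every even vertex of $H$ lies in $I$ or is a vertex $q_i$ from Case 1, 2 or 5. In the latter case it has a neighbour in $V_{i-1}$ in $H$.
\item[(H2)] No vertex of $X_j\cup I_j$ has a neighbour outside $V_j$ in $G^+$. The only edges of $H[X\cup I]$ are the edges $c_iq_i$. In particular, the even vertices of $H$ form an independent set.
\item[(H3)] Every edge of $R_j$ meets $X_j$. If it also meets $V_{j-1}$, then it joins $y_j$ to a centre which is odd in $H$.
\item[(H4)] All neighbours of $p_j$ in $H\sm R_j$ lie in $V_{j-1}$. In Cases 1--3 the same holds for $q_j$.
\item[(H5)] In Case 6, every neighbour of $y_j$ in $V(F_j)\sm\{p_j\}$ lies in $I_j$.
\end{itemize}
\end{prop}

\begin{proof}
The odd vertices of $G$ lose no edge, and each vertex of $L_j$ loses exactly one. The centre $x$ loses $|N(x)|-1$ edges in Case~2 and $|N(x)|$ edges in Cases 3--6. The centre $z$ loses $|N(z)|$, $|N(z)\sm N(x)|$ and $|N(z)\sm N(x)|-1$ edges in Cases 3, 4 and~5 respectively. All these numbers are odd, which gives the first part of (H1) and also (H3).

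Properties (H2) and (H4) follow from the construction, since in Cases 2 and~3 the two centres have no common neighbour in $F_j$. If $q_j$ is even in Case 1 or~2, then it has an edge outside $R_j$, and this edge leads to $V_{j-1}$ by (H4). In Case~5 every vertex of $F_j$ has a neighbour in $V_{j-1}$. This completes (H1). Finally, a vertex $v$ as in (H5) satisfies $v\notin N(x)$ and $N(v)\In N(x)=L_j$.
\end{proof}

\section{Decomposing the graph without its stars}\label{sec:inner}

In this section we decompose $H$ in such a way that each reserved path grows into a member whose vertices we can control.

\begin{lemma}\label{lem:inner}
After possibly extending some of the paths $R_j$ from Case~6 by an edge from $y_j$ to $I_j$, the following holds. The graph $H$ has a path decomposition with at most $|H|/2$ members, among which are distinct paths $P_1,\dots,P_s$ such that for all $j$,
\begin{itemize}
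\item[(i)] $P_j$ contains $V(R_j)\sm V_{j-1}$;
\item[(ii)] every vertex of $P_j$ outside $V_{j-1}\cup V(R_j)$ is even in $H$ and is not bare.
\end{itemize}
\end{lemma}

\begin{proof}
We delete edges from $H$ in $s+1$ rounds until a forest remains, and then restore them in reverse order. In round $j\le s$ we delete $R_j$. Every other deletion will be \emph{reversible}, meaning that it satisfies the hypotheses of Lemma~\ref{lem:routes} or Lemma~\ref{lem:cycle}.

Let $K$ denote the current graph, and let $Z$ be the set of ends of the reserved paths deleted so far. Unless stated otherwise, parity and adjacency refer to $K$. A vertex is \emph{active} if it is even and does not lie in $Z$. At the start of round $j$ we will have $|Z|=2(j-1)$, and the following will hold.
\begin{itemize}
\item[(K1)] The vertices of $Z$ are even. They and all their neighbours lie in $V_{j-1}$.
\item[(K2)] Every cycle of $K$ has at least three vertices outside $Z$.
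\item[(K3)] No two active vertices are joined by a $Z$-path.
\item[(K4)] $K$ contains $R_j,\dots,R_s$. An active vertex outside $V_{j-1}$ is even in $H$, and none of its edges has been deleted.
\end{itemize}
For $j=1$ we have $K=H$ and $Z=\emptyset$, and these properties follow from (H2).

By (K2), $T_K(r,Z)$ is a tree for every $r\notin Z$. Indeed, otherwise its non-terminal vertices span a cycle or some terminal has two neighbours among them. Either way there is a cycle with at most two vertices outside $Z$.

\medskip\noindent\textbf{Step 1:} Clearing the vertices of $V_{j-1}$.

Suppose that $u\in V_{j-1}$ is odd and that the set $S$ of active terminals of $T_K(u,Z)$ is non-empty. By (K3) their routes are edge-disjoint. To \emph{clear} $u$ means to delete $\rho(S)$. Afterwards all terminals of the tree are odd. Moreover, before the deletion all terminals of $T_K(v,Z)$ are odd for each $v\in S$, again by (K3). So the deletion is reversible by Lemma~\ref{lem:routes} with $U=Z$.

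Only $u$ can become active, and then no $Z$-path joins it to another active vertex. Every deleted edge meets $V_{j-1}$, and if it has an endvertex outside $V_{j-1}$, then this endvertex was active. So by (H3) no edge of a reserved path is deleted. Hence (K1)--(K4) are preserved.

We clear vertices for as long as possible. We claim that afterwards
\begin{equation}\label{eq:clear}
\text{no active vertex has a neighbour in $V_{j-1}$.}
\end{equation}
Suppose that an active vertex $a$ has such a neighbour $b$. Start with the edge $ab$ and continue along unused edges while the current vertex lies in $Z$. This is possible by (K1), and no vertex is repeated by (K2). We arrive at a vertex of $V_{j-1}\sm Z$, which is odd by (K3). This vertex could be cleared, a contradiction. Note that (K1), (K3) and \eqref{eq:clear} imply that all neighbours of an active vertex are odd.

If $j=s+1$, we now skip to Step~5. So let $j\le s$. In Case~6, if $y_j$ has a neighbour $v\notin V_{j-1}\cup\{p_j\}$ in $K$, then we extend $R_j$ by $y_jv$ and redefine $q_j:=v$. By (H5) we have $v\in I_j$.

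Write $p:=p_j$, $q:=q_j$ and $y:=y_j$, and let $K'$ always stand for $K\sm R_j$. By (H1), (K4) and \eqref{eq:clear}, all vertices of $R_j$ outside $V_{j-1}$ are odd. By (K1) they have no neighbours in $Z$, and in particular $y\notin Z$. We will also use the following fact.
\begin{equation}\label{eq:triangle}
\text{If $w\in\{p,q\}\sm V_{j-1}$, $b\notin V_{j-1}$ and $wb\in E(K')$, then $wb$ lies in no triangle.}
\end{equation}
Indeed, by (H4) such an edge exists only in Cases 4--6, and it is an edge of $F_j$.

Let $Y:=\{y\}$ if $y$ is defined and currently active, and let $Y:=\emptyset$ otherwise. Whenever \eqref{eq:clear} holds and $w\in\{p,q\}\sm V_{j-1}$,
\begin{equation}\label{eq:tree}
\text{$T_K(w,Y)$ is a tree whose even terminals are the active neighbours of $w$ in $K'$.}
\end{equation}
To see this, note that if $w$ is adjacent to $y$, then $wy$ is the edge of $R_j$ at $w$. If moreover $y$ is active, then its neighbours are odd and lie outside $V_{j-1}$. So by \eqref{eq:triangle} it has no common neighbour with $w$. In all other situations the tree is a star, and the neighbour of $w$ on $R_j$ is odd.

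\medskip\noindent\textbf{Step 2:} Removing active neighbours of $p$ and $q$.

Suppose that some $w\in\{p,q\}\sm V_{j-1}$ has a non-empty set $S$ of active neighbours in $K'$. Suppose also that $|S|$ is even, or that $w$ is joined in $K'$ to an odd vertex $u\in V_{j-1}$. Then we delete the edges from $w$ to $S$. This is reversible by Lemma~\ref{lem:routes} with root $w$ and $U=Y$. Here we use \eqref{eq:tree} and the fact that, for $v\in S$, the graph $T_K(v,Y)$ is a star with odd terminals.

If $|S|$ is odd, we next delete $wu$. This is reversible by Lemma~\ref{lem:routes} with root $u$, $U=Z$ and the single terminal $w$, since the other terminals of $T_K(u,Z)$ are odd by \eqref{eq:clear}. Now $w$ is odd again. Only $u$ can have become active, and no $Z$-path joins it to another active vertex. So (K1)--(K4) hold, and we clear vertices until \eqref{eq:clear} holds again. This does not affect $R_j$, whose vertices outside $V_{j-1}$ are odd.

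We repeat this for as long as possible. At the end, $p$ has no active neighbour in $K'$. Indeed, $p$ has an even number of neighbours in $K'$, and they all lie in $V_{j-1}\sm Z$ by (H4). So if an odd number of them are active, then one of them is odd.

If $q\in V_{j-1}$, then we are in Case~6, $q=y$, and $p$ is the only neighbour of $q$ outside $V_{j-1}$. So \eqref{eq:clear} shows that $q$ is odd and has no active neighbour. In general, if $q$ has active neighbours in $K'$, then their number is odd and $q$ is not joined in $K'$ to any odd vertex of $V_{j-1}$.

\medskip\noindent\textbf{Step 3:} Removing cycles.

Let $Z':=Z\cup\{p,q\}$, and suppose that $C$ is a cycle of $K'$ with at most two vertices outside $Z'$. We claim that these vertices are odd and lie in $V_{j-1}$, and that if $q\in V(C)$, then $q$ has no active neighbour in $K'$.

Each vertex of $C$ outside $Z'$ has a neighbour on $C$ in $Z'$. The neighbours of $Z\cup\{p\}$ in $K'$ lie in $V_{j-1}$ and are not active, and the same holds for the neighbours of $q$ if $q\in V_{j-1}$. So we may assume that $q\in V(C)\sm V_{j-1}$. Then $q$ has no neighbour in $Z'$ in the graph $K'$. Hence its two neighbours $a,b$ on $C$ are precisely the vertices of $C$ outside $Z'$. If $C$ is not a triangle, then each of $a,b$ has a neighbour on $C$ in $Z\cup\{p\}$, so both are odd vertices of $V_{j-1}$. If $C$ is a triangle, then $a,b\in V_{j-1}$ by \eqref{eq:triangle}, and they are odd by \eqref{eq:clear}. In either case, the last sentence of Step~2 shows that $q$ has no active neighbour in $K'$. This proves the claim.

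The deletion of $C$ from $K$ is reversible by Lemma~\ref{lem:cycle} with $U=Z\cup Y$. Indeed, $C$ avoids $Y$, so it has at least three vertices $r$ outside $U$, and they are odd. If $r\in V_{j-1}$, then \eqref{eq:clear} shows that $T_K(r,U)=T_K(r,Z)$ and that the terminals of this tree are odd. Otherwise $r\in\{p,q\}$ and $T_K(r,U)=T_K(r,Y)$, so we can use \eqref{eq:tree} and the claim.

We delete such cycles until none is left. This changes no parities. As the cycles lie in $K'[V_{j-1}\cup\{p,q\}]$, no edge of a reserved path is deleted.

\medskip\noindent\textbf{Step 4:} Removing the reserved path.

Delete $R_j$ and add $p$ and $q$ to $Z$. Both vertices are now even, and (K2) holds by Step~3. Suppose that $q$ has active neighbours. Choose one of them, say $v_0$, let $S$ be the set of the others, and delete the edges from $q$ to $S$. Since $|S|$ is even, $q$ remains even.

This last deletion is reversible by Lemma~\ref{lem:routes} with root $q$ and $U=\{v_0\}$. Indeed, $q$ and $v_0$ have no common neighbour by \eqref{eq:clear} and \eqref{eq:triangle}. The neighbours of $q$ outside $S\cup\{v_0\}$ are odd. No vertex of $S\cup\{v_0\}$ is adjacent to $p$, so all their neighbours other than $q$ are still odd. For later use, note that $v_0\in V_{j-1}$, since the other neighbours of $q$ lie in $L_j$ and are therefore odd by (K4).

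Now at most one edge joins an active vertex to $Z$, so (K3) holds. Property (K1) for round $j+1$ follows from (H2) and, if $q=y$, from Step~2. Property (K4) has been maintained throughout. This completes round $j$.

\medskip\noindent\textbf{Step 5:} Building the decomposition.

In round $s+1$ the set $V_s$ contains all vertices. So after Step~1 all active vertices are isolated. The deletion of any cycle is then reversible by Lemma~\ref{lem:cycle} with $U=Z$, and we delete cycles until $K$ is a forest. This forest has at most $|H|-2s$ odd vertices. By repeatedly removing a maximal path, we decompose it into at most $|H|/2-s$ paths.

We now undo all deletions in reverse order. Each $R_j$ is added as a new member, which we call $P_j$. All other deletions are undone by Lemmas~\ref{lem:routes} and~\ref{lem:cycle}. We obtain a path decomposition of $H$ with at most $|H|/2$ members.

The deletions undone after the creation of $P_j$ belong to Steps 1--3 of round $j$ or to earlier rounds. In each of them $U\In V_{j-1}$, and the root or the cycle is contained in $V_{j-1}\cup V(R_j)$. So $P_j$ loses no vertex outside $V_{j-1}$, which gives (i). Suppose that $P_j$ gains a vertex $v\notin V_{j-1}\cup V(R_j)$. Then $v$ belongs to the set $S$ in an application of Lemma~\ref{lem:routes}, and $v$ is not bare after this application. Just before the corresponding deletion, $v$ was active. By (K4), $v$ is even in $H$ and no earlier deletion involved an edge at $v$. So the number of ends at $v$ does not change again, which gives (ii).
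\end{proof}

\section{Path decompositions}\label{sec:paths}

It remains to restore the stars. We do so for $j=s,s-1,\dots,1$ in turn, and use $P_j$ to open the cycles which arise from the stars of step $j$. A path $P_i$ with $i<j$ may itself close into a cycle during this process. If so, we leave it closed until its own turn comes.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the decomposition given by Lemma~\ref{lem:inner}. From now on $R_j$ and $q_j$ refer to the possibly extended paths. Let $e_j:=q_j$ if $q_j\notin V_{j-1}$, and let $e_j:=p_j$ otherwise. Then $e_j\in X_j\cup I_j$. By (H1) and (H2), all neighbours of $e_j$ in $H$ are odd in $H$, and so are all vertices of $V(R_j)\sm V_{j-1}$ other than $e_j$.

Let $G_j$ be the union of $H$ and the stars of steps $j,\dots,s$. Thus $G_{s+1}=H$ and $G_1=G^+$, and a vertex of $V_{j-1}$ has the same neighbours in $G_j$ as in $H$.

Let $\cD$ denote the current decomposition. A vertex is \emph{pending} if it is a leaf of a star which has not yet been restored, or if it equals some $c_i$ and the star of $q_i$ has not yet been restored. A vertex $v$ is \emph{secure} if $\cD(v)\ge2$, or if $\cD(v)=1$ and $v$ is not pending. In what follows, the number of ends at a vertex only decreases at the moment when this vertex ceases to be pending, and then by one. So secure vertices stay secure.

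At the start of stage $j$, the family $\cD$ will be a decomposition of $G_{j+1}$ with the following properties.
\begin{itemize}
\item[(P1)] All members other than $P_1,\dots,P_j$ are paths.
\item[(P2)] For $i\le j$, the member $P_i$ contains $V(R_i)\sm V_{i-1}$.
\item[(P3)] For $i\le j$, all vertices of $P_i$ outside $V_{i-1}\cup V(R_i)$ are secure, with at most one exception if $P_i$ is a cycle.
\end{itemize}
For $j=s$ this holds by Lemma~\ref{lem:inner}, as pending vertices are odd in $H$. All applications of Lemma~\ref{lem:rotate} below have $U=\emptyset$, so no member loses a vertex in them.

\medskip\noindent\textbf{Step 1:} Making $P_j$ a path.

If $P_j$ is a cycle, remove from it an edge at $e_j$, and restore this edge by Lemma~\ref{lem:rotate} with root $e_j$. This is possible because all neighbours of $e_j$ lie in $V_j$ and are therefore odd in $G_{j+1}$. Now $P_j$ is a path, and the only change in the numbers of ends is that $e_j$ has two more. Another member can only have gained $e_j$, which is now secure.

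\medskip\noindent\textbf{Step 2:} Restoring the stars of step $j$.

We restore each star by applying Lemma~\ref{lem:rotate} with its centre as the root and its set of leaves as $S$. In the notation of Section~\ref{sec:stars}, we use the order $x,x'$ in Case~2, the order $z,x$ in Cases 3 and~4, and the order $z,z',x$ in Case~5.

With this order, no centre is adjacent to a leaf of a star which is restored before its own. For the stars of later steps this follows from (H2). Within step $j$ it holds because $F_j$ is triangle-free in Cases 2--5 and because leaves were assigned to $x$ first. Hence by (H1) and (H2) no terminal is bare, except that $q_j$ may be bare when the root is $c_j$.

In that situation Lemma~\ref{lem:rotate} may return $S'=\{q_j\}$, and we then say that the stage is \emph{blocked}. If so, $q_j$ has acquired an end and the edge $c_jq_j$ is uncovered. We restore this edge together with the next star, which is that of $q_j$, by treating $c_j$ as an additional leaf. This is possible since $c_j$ is odd in $H$ and has not lost an end so far. In all cases we obtain a decomposition of $G_j$. The member $P_j$ is still a path, as it already contained all the centres. Every new cycle contains a centre and therefore meets $P_j$.

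Let us check (P3) for $i<j$. If $P_i$ is a cycle, then it is unchanged. Suppose that $P_i$ is a path and gains a centre $r$. If it becomes a cycle, then $r$ is the permitted exception. Otherwise the number of ends at $r$ has increased, by Lemma~\ref{lem:rotate}(iii). If $r$ is pending, then it is odd in $H$ and had an end before. So $r$ is secure whether or not it is pending.

\medskip\noindent\textbf{Step 3:} Opening the cycles.

We claim that at most one bare vertex of $P_j$ has a bare neighbour. A bare vertex in $V_{j-1}$ is even in $H$. By (H1) and (H2), all its neighbours lie in $V_{j-1}$ and are odd, so they are not bare. It thus suffices to show that $P_j$ has at most one bare vertex outside $V_{j-1}$.

First consider $V(R_j)\sm V_{j-1}$. Each of its vertices other than $e_j$ is odd in $H$ and has not lost an end, with the possible exception of $c_j$ if the stage was blocked. But if the stage was blocked, then $e_j=q_j$ has an end. So this set contains at most one bare vertex. If $P_j$ was a path at the start of the stage, then the claim follows from (P3).

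If $P_j$ was a cycle, then $e_j$ had at least two ends after Step~1. So the stage was not blocked and $e_j$ is not bare. In this case $V(R_j)\sm V_{j-1}$ contains no bare vertex, and the claim again follows from (P3).

We can therefore apply Lemma~\ref{lem:open} to $P_j$ and the set of all cycles of $\cD$ other than $P_1,\dots,P_{j-1}$. These cycles become paths, and no vertex loses an end. The members $P_1,\dots,P_{j-1}$ lose no vertex, gain only secure vertices, and are unchanged if they are cycles. So (P1)--(P3) hold with $j-1$ in place of $j$.

\medskip
After stage $1$ we have a path decomposition of $G^+$. The number of members has not changed, so it is at most $|H|/2\le(n+|W|)/2$. The new vertices have degree one, so deleting them from their paths gives the required decomposition of $G$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBB} A.~Blanch\'e, M.~Bonamy and N.~Bonichon, Gallai's path decomposition in planar graphs, arXiv:2110.08870.

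\bibitem{BP} M.~Bonamy and T.J.~Perrett, Gallai's path decomposition conjecture for graphs of small maximum degree, \emph{Discrete Math.}~{\bf 342} (2019), 1293--1299.

\bibitem{BS} F.~Botler and M.~Sambinelli, Towards Gallai's path decomposition conjecture, \emph{J. Graph Theory}~{\bf 97} (2021), 161--184.

\bibitem{CFS} G.~Chen, F.~Folz and S.~Shan, Sharp bounds for the Overfull Conjecture in graphs and multigraphs, arXiv:2611.32763.

\bibitem{CFZ} Y.~Chu, G.~Fan and C.~Zhou, Path decompositions of triangle-free graphs, \emph{Discrete Math.}~{\bf 345} (2022), 112866.

\bibitem{CW} Y.~Chu and Y.~Wang, Path decompositions of Eulerian graphs, arXiv:2510.12806.

\bibitem{DK} N.~Dean and M.~Kouider, Gallai's conjecture for disconnected graphs, \emph{Discrete Math.}~{\bf 213} (2000), 43--54.

\bibitem{F} G.~Fan, Path decompositions and Gallai's conjecture, \emph{J. Combin. Theory B}~{\bf 93} (2005), 117--125.

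\bibitem{GGKO} A.~Gir\~ao, B.~Granet, D.~K\"uhn and D.~Osthus, Path and cycle decompositions of dense graphs, \emph{J. London Math. Soc.}~{\bf 104} (2021), 1085--1134.

\bibitem{GKO} S.~Glock, D.~K\"uhn and D.~Osthus, Optimal path and cycle decompositions of dense quasirandom graphs, \emph{J. Combin. Theory B}~{\bf 118} (2016), 88--108.

\bibitem{HM} P.~Harding and S.~McGuinness, Gallai's conjecture for graphs of girth at least four, \emph{J. Graph Theory}~{\bf 75} (2014), 256--274.

\bibitem{L} L.~Lov\'asz, On covering of graphs, in: \emph{Theory of Graphs (Proc. Colloq., Tihany, 1966)}, Academic Press, New York, 1968, 231--236.

\bibitem{OAI} OpenAI, A linear cycle-and-edge decomposition of every graph, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{P} L.~Pyber, Covering the edges of a connected graph by paths, \emph{J. Combin. Theory B}~{\bf 66} (1996), 152--159.

\bibitem{Y} L.~Yan, On path decompositions of graphs, PhD thesis, Arizona State University, 1998.

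\bibitem{ZLH} J.~Zhang, Q.~Liu and Y.~Hong, Gallai's path decomposition conjecture for $K_5$-minor-free graphs, arXiv:2611.21673.

\bibitem{LAC} A proof of the linear arboricity conjecture for graphs with large constant maximum degree, arXiv:2612.40224.

\bibitem{Trees} Decompositions of triangle-free graphs with a perfect matching into few trees with sublinear maximum degree, arXiv:2612.45471.

\end{thebibliography}

\end{document}
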